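\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Ricci flow and collapse to $K3$ surfaces]{Drift and attractors for the Ricci flow of manifolds collapsing to a $K3$ surface}
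\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Ricci flow of almost Ricci-flat manifolds which collapse, with bounded curvature and along torus fibres, to a manifold with special holonomy. We prove that the base drifts through its moduli space, following the gradient flow of the Hodge norm of the Euler classes. Over a $K3$ surface, we find the exact condition on the Euler lattice under which the base generically does not degenerate. The flow is then immortal, of Type IIb, and converges after rescaling to a $K3$ metric for which the span of the Euler classes splits into self-dual and anti-self-dual parts. In particular, the dynamical stability of Ricci-flat metrics fails under collapse: on $\#21(S^2\times S^3)$, Ricci flows lead from any Ricci-flat $K3$ metric to any other, up to an arbitrarily small error.
\end{abstract}

\maketitle

\section{Introduction}
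\label{sec:intro}

A basic use of the Ricci flow is to turn an approximate solution of the Einstein equation into a canonical geometry. For closed manifolds with bounded curvature, bounded diameter and small Ricci curvature, two extreme situations are well understood. If the metric is close to a Ricci-flat metric with special holonomy on the same manifold, the flow exists for all time and converges, modulo diffeomorphisms, to a nearby Ricci-flat metric. This is the dynamical stability established by Guenther, Isenberg and Knopf, Sesum, Dai, Wang and Wei, and Haslhofer and M\"uller \cite{GIK,Sesum,DWW,HM}. If the manifold collapses to a point, Guzhvina proved that the flow is immortal and that $\max|\Rm|\cdot\diam^2$ tends to zero \cite{Guz}.

In general, such manifolds collapse to Ricci-flat orbifolds of any intermediate dimension \cite{NT}. The problem that we consider here is the following. \emph{Suppose that the limit is a non-flat, dynamically stable, Ricci-flat manifold $(B,\gamma)$ of lower dimension. Is the Ricci flow immortal, and does it remain close to $(B,\gamma)$ up to scale?} To our knowledge, neither question has been answered for any non-trivial torus bundle over a simply connected $B$.

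The known results on collapsing Ricci flows concern other regimes. The theory of Lott \cite{Lott07,Lott10} assumes the Type III bound $|\Rm|\leq C/t$, which fails for the flows below. Knopf \cite{Knopf} proved the stability, among invariant metrics, of model solutions arising in that theory, and Wood \cite{Wood} recently proved that invariant flows with nilpotent fibres over a circle are immortal and of Type III. Collapsing flows of Type IIb, that is, with $t\max|\Rm|$ unbounded, are familiar in K\"ahler geometry \cite{TZ}, but there the Ricci-flat manifold is the fibre rather than the base.

To state our results we need some notation. Let $\cT$ be a moduli space of Ricci-flat metrics $\gamma_P$, $P\in\cT$, of unit volume on a closed $n$-manifold $B$, endowed with the $L^2$ metric. We assume that it is a \emph{stable family} in the sense of Definition \ref{def:stable}. Every metric with a parallel spinor on a closed simply connected manifold lies, after scaling, in such a family. Let $\pi\colon M\to B$ be a principal bundle with fibre $\TT^k=\R^k/\Z^k$, $k\geq1$, whose Euler classes $e^1,\ldots,e^k$ are linearly independent in $H^2(B,\R)$. Let $Y$ be the space of positive definite $k\times k$ matrices, with the metric $|\dot G|^2=\tr (G^{-1}\dot G)^2$. For $(P,G)\in\cT\times Y$ we set
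\begin{equation}
\label{eq:model}
g_{P,G}=\pi^*\gamma_P+\sum G_{ab}\,\theta^a\theta^b,\qquad
W(P,G)=\sum G_{ab}\int_B\langle F^a,F^b\rangle ,
\end{equation}
where $\theta$ is a connection whose curvature $F$ is $\gamma_P$-harmonic. We say that a metric $g$ on $M$ is \emph{$\delta$-collapsed over $(P,G)$} if
\[
W(P,G)\leq\delta^2,\qquad \diam(\TT^k,G)\leq\delta,\qquad \|\varphi^*g-g_{P,G}\|_{C^{2,1/2}}\leq\delta
\]
for some diffeomorphism $\varphi$. No symmetry of $g$ is assumed. Every simply connected, almost Ricci-flat manifold which collapses to $(B,\gamma_P)$ with bounded curvature takes this form after a short time (Proposition \ref{prop:collapse}).

Our first result says that the Ricci flow of such a metric follows the \emph{reduced flow}
\begin{equation}
\label{eq:reduced}
\frac{d}{ds}(P,G)=-\nabla\log W .
\end{equation}

\begin{theorem}
\label{theo:drift}
Let $\cK\subset\cT$ be compact, $k\geq 1$ and $\sigma>0$. There exist $\delta_*>0$ and $C$, independent of the bundle, with the following property. Let $(P(s),G(s))$ solve \eqref{eq:reduced} with $P(s)\in\cK$ for $s\in[0,\sigma]$, and let $g$ be $\delta$-collapsed over $(P(0),G(0))$, with $\delta\leq\delta_*$. Then the Ricci flow $g(t)$ of $g$ exists on an interval $[0,t_*]$, and there is an increasing homeomorphism $s\colon[0,t_*]\to[0,\sigma]$ such that, with $s=s(t)$,
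\[
e^{-2s/n}g(t)\quad\text{is $C\delta$-collapsed over}\quad\big(P(s),e^{-2s/n}G(s)\big).
\]
If $B$ is a $K3$ surface, $\delta_*$ and $C$ do not depend on $\sigma$.
\end{theorem}

The path $P(s)$ is unchanged when $G(0)$ is multiplied by a constant. Shrinking the fibres therefore slows the drift of the base, but does not shorten it.

Over the $K3$ manifold $S$ we can follow the drift for all time. Let $Q$ be the intersection form on $H=H^2(S,\R)$, and let $\Gr$ be the symmetric space of positive $3$-planes in $H$. A \emph{root} is an integral class of square $-2$. Here $\cT$ is the open set $\Gr^\circ$ of planes which are orthogonal to no root. Let $E\subset H$ be the span of the Euler classes. We call $E$ \emph{admissible} if $Q|_E$ is non-degenerate and neither $E$ nor $E^\perp$ is a negative definite subspace containing a root.

\begin{theorem}
\label{theo:K3}
Let $M\to S$ be a $\TT^k$-bundle as above, and set $p=\frac{k}{2k+2}$. Fix $(P_0,G_0)\in\Gr^\circ\times Y$, and let $g(t)$ denote the Ricci flow of any metric which is $\delta$-collapsed over $(P_0,\lambda G_0)$ for some $\lambda>0$.
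\begin{enumerate}
\item[i)] Assume that $E$ is admissible. For $(P_0,G_0)$ in an open set of full measure, and $\delta$ small, $g(t)$ is immortal. As $t\to\infty$, $(M,t^{-p}g(t))$ converges in the Gromov-Hausdorff sense to $(S,c\,\gamma_{P_\infty})$, where $c>0$ and
\begin{equation}
\label{eq:attractor}
E=(E\cap P_\infty)\oplus(E\cap P_\infty^\perp).
\end{equation}
Moreover, $t^{p}\max|\Rm|$ and $t^{-p}\Vol$ have finite positive limits, and $t\max|\Ric|$ is bounded.
\item[ii)] Assume that $E$ is not admissible. For every $(P_0,G_0)$ and every $D$, if $\delta$ is small, then $\max|\Rm|\cdot\diam^2>D$ at some time.
\end{enumerate}
\end{theorem}

We refer to Theorem \ref{thm:immortal} for a more precise form of i). Since $p<1$, these flows are of Type IIb. Our last result shows that the limit need not be anywhere near the initial base.

\begin{theorem}
\label{theo:connect}
Let $\gamma$ and $\gamma'$ be any two Ricci-flat metrics of unit volume on $S$. There are metrics $g_i$ on $\#21(S^2\times S^3)$, with uniformly bounded curvature and $\max|\Ric(g_i)|\to0$, which converge to $(S,\gamma)$ in the Gromov-Hausdorff sense and have the following property. The Ricci flow of $g_i$ is immortal and converges after rescaling to a Ricci-flat $K3$ surface $(S,\gamma_i')$, and $\gamma_i'\to\gamma'$ modulo diffeomorphisms.
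\end{theorem}

The convexity which controls \eqref{eq:reduced} is that of Kempf and Ness \cite{KN}. Geometric invariant theory was applied to the Ricci flow of nilpotent groups by Lauret \cite{Lauret}. We call the solutions of \eqref{eq:attractor} \emph{attractors}, after the analogous points in supergravity \cite{Moore}. When $E$ is negative definite they give the torus bundles with anti-self-dual curvature considered by Goldstein and Prokushkin \cite{GP}. We do not treat collapse to orbifolds, and in case ii) of Theorem \ref{theo:K3} we do not decide whether the flow is immortal.

\section{Background on Ricci-flat metrics and torus bundles}
\label{sec:background}

In this section we collect the facts that we need about the base and about the metrics \eqref{eq:model}. Throughout, $B$ is a closed connected $n$-manifold with $b_1(B)=0$.

\subsection{Stable families}

We write $\Delta_L=-\nabla^*\nabla+(\text{curvature terms})$ for the Lichnerowicz Laplacian. If $\gamma$ is Ricci-flat, the elements of $\ker\Delta_L$ have constant trace. Hence $\ker\Delta_L=\R\gamma\oplus\cN_\gamma$, where $\cN_\gamma$ consists of trace-free tensors.

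\begin{defn}
\label{def:stable}
A \emph{stable family} is a Riemannian manifold $\cT$ with an open cover and, on each open set, a smooth family $\gamma_P$ of Ricci-flat metrics of unit volume on $B$, such that:
\begin{enumerate}
\item[i)] $\Delta_L\leq0$ for every $\gamma_P$.
\item[ii)] For $v\in T_P\cT$ we have $\partial_v\gamma=\kappa_v+\mathcal{L}_{X_v}\gamma_P$, where $v\mapsto\kappa_v$ is a linear isometry onto $(\cN_{\gamma_P},L^2)$, and $X_v$ is linear in $v$ and smooth in $P$.
\item[iii)] The metrics assigned to a point by two open sets differ by a diffeomorphism acting trivially on $H^2(B,\Z)$.
\end{enumerate}
\end{defn}

If $B$ is simply connected and $\gamma$ has a parallel spinor, the nearby Ricci-flat metrics in a slice also have parallel spinors, and all their infinitesimal deformations are integrable \cite{AKWW}. They satisfy i) by \cite{DWW}. Those of unit volume thus form a stable family. For the $K3$ manifold there is a global statement. Let $\Gamma$ be the isometry group of the lattice $H^2(S,\Z)$. From the Torelli theorem for Einstein metrics (see \cite[Chapter 12.K]{Besse}, \cite[Section 3]{Baraglia} and \cite{Looijenga}) we have:

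\begin{prop}
\label{prop:Torelli}
With a suitable $O(Q)$-invariant metric, $\Gr^\circ$ is a stable family on $S$, in which $P$ is the space of classes of self-dual $\gamma_P$-harmonic forms. The map $P\mapsto\gamma_P$ identifies $\Gamma\backslash\Gr^\circ$ homeomorphically with the space of isometry classes of Ricci-flat metrics of unit volume on $S$.
\end{prop}

Let us recall why the $L^2$ metric is invariant. Trace-free symmetric tensors are sections of $\mathrm{Hom}(\Lambda^+,\Lambda^-)$, and $\Lambda^+$ is trivialized by parallel forms. Thus $-\Delta_L$ becomes the Hodge Laplacian on triples of anti-self-dual forms, and $\cN_{\gamma_P}=\mathrm{Hom}(P,P^\perp)$. This identification is the derivative of the period map, and is an isometry up to a universal factor.

The complement of $\Gr^\circ$ is the locally finite union of the \emph{walls} $\{P : P\perp\alpha\}$, for $\alpha$ a root. Each wall is a submanifold of codimension $3$.

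\subsection{The model metrics}
\label{sec:models}

Fix a stable family $\cT$, a compact set $\cK\subset\cT$, and finitely many relatively compact charts covering a neighbourhood of $\cK$. Unless otherwise stated, constants depend only on these data and on $k$. In particular, they depend neither on $G$ nor on the bundle.

Since $b_1(B)=0$, the connection in \eqref{eq:model} is unique up to gauge. By Definition \ref{def:stable} iii), $g_{P,G}$ is well defined up to isometry. We write
\[
N^{ab}(P)=\int_B\langle F^a,F^b\rangle,\qquad \eps^2=W=\tr(GN),\qquad d(G)=\diam(\TT^k,G),
\]
and assume $\eps\leq1$. Set $\vartheta=G^{1/2}\theta$ and $\Phi=G^{1/2}F$. The forms $\Phi^a$ are harmonic, with total $L^2$ norm $\eps$, so $\Phi=O(\eps)$ in every $C^m$.

We denote by $\|\cdot\|_m$ the $C^{m,1/2}$ norm of $g_{P,G}$, where the H\"older seminorm is defined by parallel transport along all geodesics of length at most one. Over a ball $U\subset B$, the metric lifts to $U\times\R^k$ as
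\begin{equation}
\label{eq:chart}
\gamma_P+|dy+\omega|^2,\qquad d\omega=\Phi,\qquad \omega=O(\eps)\ \text{in every }C^m .
\end{equation}
Thus $\|\cdot\|_m$ is uniformly equivalent to the usual norm in these charts. Applying the Schauder estimates there, we see that they hold on $M$ with uniform constants, however small the fibres are.

Using the coframe $\vartheta$, we identify $\TT^k$-invariant symmetric $2$-tensors on $M$ with sections of
\[
S^2T^*B\ \oplus\ (T^*B\otimes\R^k)\ \oplus\ S^2\R^k .
\]
On this bundle consider $L=\Delta_L^{\gamma_P}\oplus(-\nabla^*\nabla)\oplus(-\nabla^*\nabla)$. As $B$ has no parallel $1$-forms, $\ker L$ consists of the tensors
\[
\kappa(a,v,A)=(a\gamma_P+\kappa_v)\oplus0\oplus A,\qquad a\in\R,\quad v\in T_P\cT,\quad A\in S^2\R^k .
\]
Let $\Pi$ be the $L^2$ projection onto $\ker L$. For an arbitrary tensor $h$ on $M$, we let $\bar h$ be its average over $\TT^k$ and put $\Pi h=\Pi\bar h$. Since $L\leq0$ and $\dim\ker L$ is constant, there are $C_0$ and $\mu>0$ such that, for invariant $u$,
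\begin{equation}
\label{eq:gap}
\|e^{tL}(1-\Pi)u\|_2\leq C_0e^{-\mu t}\|u\|_2,\qquad t\geq0 .
\end{equation}

\begin{lemma}
\label{lem:model}
Let $P\in\cK$ and $\Theta=-2\Ric(g_{P,G})$.
\begin{enumerate}
\item[i)] On invariant tensors, the Lichnerowicz Laplacian of $g_{P,G}$ is $L+\eps R$, where $R$ is of first order, with coefficients bounded in every $C^m$.
\item[ii)] $\Theta=O(\eps^2)$ in every $C^m$, and $\Pi\Theta=\kappa(\frac2nW,v,A)$, where
\[
A=-G^{1/2}NG^{1/2},\qquad (v,G^{1/2}AG^{1/2})=-\nabla W .
\]
\item[iii)] The gradient and the Hessian of $f=\log W$ are uniformly bounded on $\cK\times Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete an orthonormal coframe of $B$ with $\vartheta$. Since $d\vartheta=\Phi$, the connection forms of $g_{P,G}$ differ from those of $B\times\R^k$ by terms linear in $\Phi$. The curvatures differ by terms of the form $\nabla\Phi$ and $\Phi*\Phi$. The components of an invariant tensor are functions on $B$, and i) follows.

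As $\Ric(\gamma_P)=0$ and $d^*\Phi=0$, O'Neill's formulae \cite[Chapter 9]{Besse} give
\[
\Theta_{ij}=\sum_{a,l}\Phi^a_{il}\Phi^a_{jl},\qquad \Theta_{ia}=0,\qquad \Theta_{ab}=-\langle\Phi^a,\Phi^b\rangle .
\]
The first block has trace $2\sum|\Phi^a|^2$. Integrating over $B$ gives the coefficient $\frac2nW$ and the matrix $A$, and the $Y$-component of $\nabla W$ is $GNG$. Next, $W$ is unchanged by the flow of $X_w$, for $w\in T_P\cT$, and the variation of a harmonic representative is exact, hence orthogonal to harmonic forms. Since $\kappa_w$ is trace-free, we obtain $\partial_wW=-\int_B\sum\Theta_{ij}(\kappa_w)_{ij}$. This proves ii).

The matrix $N(P)$ is a Gram matrix for the Hodge inner product on $H^2(B,\R)$, which is smooth in $P$. Its first two derivatives therefore lie between $-CN$ and $CN$. The geodesics of $Y$ are the curves $G^{1/2}e^{sA}G^{1/2}$. Hence $|\nabla W|+|\nabla^2W|\leq CW$, which is iii).
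\end{proof}

\subsection{Collapsing sequences}

The next result is not needed in the proofs of our theorems, but it shows that their hypothesis is the general one.

\begin{prop}
\label{prop:collapse}
Let $(M_i,g_i)$ be closed simply connected manifolds of dimension $n+k$, with uniformly bounded curvature and $\max|\Ric(g_i)|\to0$, which converge to $(B,\gamma_P)$ in the Gromov-Hausdorff sense. For large $i$, $M_i$ is a principal $\TT^k$-bundle over $B$ with independent Euler classes. Moreover, there are $t_0>0$, $G_i\in Y$ and $\delta_i\to0$ such that $g_i(t_0)$ is $\delta_i$-collapsed over $(P,G_i)$.
\end{prop}

\begin{proof}
The flows exist with bounded curvature up to a fixed time $t_0$. By Shi's estimates, all derivatives of the curvature of $g_i(t_0)$ are uniformly bounded. The maximum principle for $\partial_t\Ric=\Delta_L\Ric$ shows that $\Ric\to0$ uniformly on $[0,t_0]$, so the metrics $g_i(t_0)$ have the same limit.

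By \cite{Fukaya} and \cite[Sections 2--4]{CFG}, there are then fibrations $\pi_i\colon M_i\to B$, with affine structure group and infranil fibres of diameter tending to zero, and invariant metrics $\bar g_i$ with $g_i(t_0)-\bar g_i\to0$ in every $C^m$. For $\bar g_i$, the map $\pi_i$ is a Riemannian submersion onto a metric converging smoothly to $\gamma_P$, and $\nabla d\pi_i$ is bounded in every $C^m$.

As $M_i$ is simply connected, so is $B$, and $\pi_2(B)$ surjects onto the fundamental group of the fibre. The fibre is thus a torus, the bundle is principal, and its Euler classes are independent. The metric $\bar g_i$ is given by a metric on $B$, a fibre metric $\tilde G_i\colon B\to Y$, and a connection $\theta_i$ with curvature $F_i$. Put $G_i=\tilde G_i(b)$ for a fixed $b\in B$, and work in a $G_i$-orthonormal basis of $\R^k$. By the bounds on $\nabla d\pi_i$, the pairs $(\tilde G_i,F_i)$ subconverge smoothly to a pair $(\tilde G,F)$, whose associated local metrics are Ricci-flat.

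With $\rho=(\det\tilde G)^{1/2}$, the trace of the vertical equations reads $\operatorname{div}\nabla\rho=\frac12\rho|F|^2_{\tilde G}$ (see \cite[Section 4]{Lott10}). Hence $F=0$ and $\rho$ is constant. The trace of the horizontal equations then gives $|\tilde G^{-1}d\tilde G|^2=0$. Therefore $\tilde G_i\to I$ and $F_i\to0$. Finally, since $b_1(B)=0$, $\theta_i$ differs from a connection with harmonic curvature by an exact form, which is removed by a gauge transformation, plus a form tending to zero.
\end{proof}

\section{The drift of the Ricci flow}
\label{sec:drift}

In this section we prove Theorem \ref{theo:drift}. We run the flow for a fixed time, absorb the component in $\ker L$ into a change of the parameters, rescale, and repeat. The point is that the errors made in all the steps have a small sum.

\subsection{One step}

We first compare the models attached to nearby parameters.

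\begin{lemma}
\label{lem:nearby}
Let $P\in\cK$, let $\kappa=\kappa(a,v,A)$ be small, and set
\begin{equation}
\label{eq:newparameters}
P'=\exp_Pv,\qquad G'=e^{-a}G^{1/2}e^AG^{1/2}.
\end{equation}
There is a $\TT^k$-equivariant diffeomorphism $\psi$ such that, in every $C^m$,
\[
e^a\psi^*g_{P',G'}=g_{P,G}+\kappa+O(|\kappa|^2+\eps|\kappa|).
\]
\end{lemma}

\begin{proof}
Choose the connection for $P'$ to be $\theta'=\theta+\pi^*\beta$, with $\beta$ coclosed for $\gamma_P$. Harmonic representatives are smooth in $P$ and linear in the class, so $G^{1/2}\beta=O(\eps|v|)$. Let $\psi$ be the time-one flow of the $\theta$-horizontal lift of $-X_v$. The Lie derivative of $\vartheta$ along this lift is $-\iota_{X_v}\Phi$. Hence
\[
\tilde\vartheta:=G^{1/2}\psi^*\theta'=\vartheta+O(\eps|v|).
\]
By Definition \ref{def:stable} ii), the induced diffeomorphism of $B$ pulls $\gamma_{P'}$ back to $\tilde\gamma=\gamma_P+\kappa_v+O(|v|^2)$. The result follows from
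\[
e^a\psi^*g_{P',G'}=e^a\pi^*\tilde\gamma+\sum(e^A)_{bc}\,\tilde\vartheta^b\tilde\vartheta^c .\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:step}
There exist $T\geq1$, $\delta_1>0$ and $C$ with the following property. Let $P\in\cK$, and let $g=g_{P,G}+h$ be a smooth metric with $\|h\|_2,\eps,d(G)\leq\delta_1$. Then the Ricci flow of $g$ exists on $[0,T]$ and stays, modulo diffeomorphisms, within $C(\|h\|_2+\eps^2)$ of $g_{P,G}$ in the norm $\|\cdot\|_2$. Moreover, $g(T)$ is isometric to $e^a(g_{P',G'}+h')$, where
\begin{gather}
(P',e^aG')=\exp_{(P,G)}(-T\nabla W+\xi),\qquad a=\tfrac2nTW+\zeta,\qquad |\xi|+|\zeta|\leq C|\Pi h|,\label{eq:step1}\\
\|h'\|_2\leq\tfrac14\|h\|_2+C\eps^2,\qquad |\Pi h'|\leq C(\|h\|_2+\eps)(\|h\|_2+\eps^2).\label{eq:step2}
\end{gather}
Here the norm and the projection of $h'$ are those attached to $(P',G')$.
\end{prop}

\begin{proof}
Fix $T\geq1$ for the moment, and write $C_T$ for constants which may also depend on $T$. Put $q=(\|h\|_2+\eps)(\|h\|_2+\eps^2)$. The Ricci-DeTurck flow with background $g_{P,G}$ is $g_{P,G}+h(t)$, where
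\[
\partial_th(t)=\Delta_Lh(t)+\Theta+\mathcal{R}(h(t)),\qquad h(0)=h,
\]
and $\mathcal{R}$ is a quasilinear operator of second order which vanishes quadratically at zero. We apply the maximum principle, the Schauder estimates in the charts \eqref{eq:chart}, and the contraction principle. If $\delta_1$ is small in terms of $T$, they give a solution on $[0,T]$ with $\|h(t)\|_2\leq C_T(\|h\|_2+\eps^2)$ and
\[
\Big\|h(T)-e^{T\Delta_L}h-\int_0^Te^{t\Delta_L}\Theta\,dt\Big\|_2\leq C_T(\|h\|_2+\eps^2)^2 .
\]

We treat the non-invariant part first. The tensor $u=e^{T\Delta_L}(h-\bar h)$ has zero average, and $\|u\|_3\leq C_T\|h\|_2$ by parabolic smoothing. In the charts \eqref{eq:chart}, $u$ is therefore an average of differences $u(\cdot\,,y)-u(\cdot\,,y+w)$ with $|w|\leq d(G)$. Consequently,
\begin{equation}
\label{eq:noninvariant}
\|u\|_2\leq C_T\,d(G)\|h\|_2 .
\end{equation}
In the invariant terms we may replace $\Delta_L$ by $L$. By Lemma \ref{lem:model} and Duhamel's formula, the error is at most $C_T\eps(\|h\|_2+\eps^2)$. We conclude that $h(T)=\kappa+r_1+r_2$, where $\|r_2\|_2\leq C_Tq$ and
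\[
\kappa=\Pi h+T\,\Pi\Theta,\qquad r_1=u+e^{TL}(1-\Pi)\bar h+\int_0^Te^{tL}(1-\Pi)\Theta\,dt .
\]
By \eqref{eq:gap} and \eqref{eq:noninvariant},
\[
\Pi r_1=0,\qquad \|r_1\|_2\leq\big(C_0e^{-\mu T}+C_Td(G)\big)\|h\|_2+C_T\eps^2 .
\]

Write $\kappa=\kappa(a,v,A)$ and define $(P',G')$ by \eqref{eq:newparameters}. Then \eqref{eq:step1} follows from Lemma \ref{lem:model} ii). With $\psi$ as in Lemma \ref{lem:nearby}, define $h'$ by
\[
e^a\psi^*(g_{P',G'}+h')=g_{P,G}+h(T).
\]
Since $|\kappa|\leq C_T(\|h\|_2+\eps^2)$, we have $\|e^a\psi^*h'-r_1\|_2\leq C_Tq$. For small $\delta_1$, the norms of $\psi^*g_{P',G'}$ and $g_{P,G}$ are equivalent, with a constant independent of $T$. Thus, for some $C_1$ independent of $T$,
\[
\|h'\|_2\leq C_1\big(C_0e^{-\mu T}+C_Td(G)\big)\|h\|_2+C_T(\eps^2+q).
\]
We now choose $T$ with $C_1C_0e^{-\mu T}\leq\frac18$, and then $\delta_1$. This gives the first inequality in \eqref{eq:step2}.

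For the second, note that $\psi$ commutes with averaging. After pull-back by $\psi$, the new base metric and vertical coframe differ from the old ones by $O(|\kappa|)$, up to a constant rotation of $\R^k$ which commutes with $\Pi$. As $\dim\ker L$ is constant, the two projections differ by $O(|\kappa|)$. Since $\Pi r_1=0$, we obtain $|\Pi h'|\leq C(|\kappa|\,\|r_1\|_2+q)\leq Cq$.
\end{proof}

\begin{remark}
A related combination of fibre averaging and the Ricci-DeTurck gauge is used by Lott for collapsing flows in dimension three \cite{Lott26}.
\end{remark}

\subsection{Iteration}
\label{sec:iteration}

Let $g$ be $\delta$-collapsed over $(P_0,G_0)$. As long as Proposition \ref{prop:step} applies, it produces times $t_j$ and scales $\lambda_j$, with
\[
t_0=0,\qquad\lambda_0=1,\qquad t_{j+1}=t_j+T\lambda_j,\qquad\lambda_{j+1}=e^{a_j}\lambda_j,
\]
such that $g(t_j)$ is isometric to $\lambda_j(g_{P_j,G_j}+h_j)$. We set
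\[
\eps_j^2=W(P_j,G_j),\qquad \tau_j=T\eps_j^2,\qquad s_j=\sum_{l<j}\tau_l,\qquad z_j=(P_j,\lambda_jG_j).
\]
Multiplying $G$ by a constant is an isometry of $\cT\times Y$, and it changes $f=\log W$ by a constant. Hence \eqref{eq:step1} becomes
\begin{equation}
\label{eq:Euler}
z_{j+1}=\exp_{z_j}(-\tau_j\nabla f+\xi_j),\qquad a_j=\tfrac2n\tau_j+\zeta_j,\qquad \eps_j^2=\lambda_j^{-1}e^{f(z_j)},
\end{equation}
with $|\xi_j|+|\zeta_j|\leq C|\Pi h_j|$.

\begin{lemma}
\label{lem:iteration}
Put $\nu_j=4^{-j}\delta+\eps_j^3$. If $\delta$ is small, the iteration continues as long as $P_j\in\cK$, and
\begin{gather}
\eps_j^2\leq2e^{-2s_j/n}\eps_0^2,\qquad G_j\leq2e^{-2s_j/n}G_0,\qquad \tfrac12\leq\eps_{j+1}^2/\eps_j^2\leq2,\label{eq:it1}\\
\|h_j\|_2\leq4^{-j}\delta+C\eps_j^2,\qquad |\Pi h_j|\leq C\nu_j,\qquad\sum_{l\leq j}\nu_l\leq C\delta .\label{eq:it2}
\end{gather}
If it never stops, then $s_j\to\infty$.
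\end{lemma}

\begin{proof}
We argue by induction, the bounds on $\eps_0$, $G_0$ and $h_0$ being clear. Assume the bounds on $\eps_l$, $G_l$ and $h_l$ for $l\leq j$. If $\delta$ is small and $P_j\in\cK$, they allow us to apply Proposition \ref{prop:step}. Since $\tau_l\leq1$, they also give
\[
\sum_{l\leq j}\eps_l^3\leq\frac{\sqrt2\,\delta}{T}\sum_{l\leq j}e^{-s_l/n}\tau_l\leq C\delta,
\]
which is the last inequality in \eqref{eq:it2}.

By \eqref{eq:Euler} and Lemma \ref{lem:model} iii), for $l\leq j$ we have
\begin{equation}
\label{eq:ratio}
\log(\eps_{l+1}^2/\eps_l^2)=-\tau_l\big(|\nabla f|^2+\tfrac2n\big)+O(\nu_l),
\end{equation}
where we used $\tau_l^2\leq C\nu_l$. This proves the bound on $\eps_{j+1}/\eps_j$ and, after summation, that on $\eps_{j+1}$. By Lemma \ref{lem:model} ii), the matrix $A$ in step $l$ is negative definite up to $O(\nu_l)$. Hence $G_{l+1}\leq e^{-2\tau_l/n+C\nu_l}G_l$, and the bound on $G_{j+1}$ follows.

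Let $C'$ be the constant of \eqref{eq:step2}. If $\|h_j\|_2\leq4^{-j}\delta+4C'\eps_j^2$, then
\[
\|h_{j+1}\|_2\leq4^{-j-1}\delta+2C'\eps_j^2\leq4^{-j-1}\delta+4C'\eps_{j+1}^2 .
\]
The second inequality in \eqref{eq:step2} gives $|\Pi h_{j+1}|\leq C\nu_{j+1}$, with $C$ depending only on $C'$. This closes the induction.

Finally, if $\sum\tau_l<\infty$, then \eqref{eq:ratio} shows that $\eps_j$ has a positive limit, which contradicts $\tau_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:drift}]
We apply the above to a compact neighbourhood $\cK'$ of $\cK$. Let $\Psi_s$ be the flow of \eqref{eq:reduced}. The manifold $\cT\times Y$ has bounded geometry over $\cK'$. By \eqref{eq:Euler} and Lemma \ref{lem:model} iii),
\begin{equation}
\label{eq:pseudo}
\dist\big(z_{j+1},\Psi_{\tau_j}(z_j)\big)\leq C(|\xi_j|+\tau_j^2)\leq C\nu_j .
\end{equation}
If $\nabla^2f\geq-b$ with $b\geq0$, then $\Psi_\tau$ expands small distances by at most $e^{b\tau}$. Summing \eqref{eq:pseudo} and the formula for $a_j$, we find that, while $s_j\leq\sigma$,
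\begin{equation}
\label{eq:shadow}
\dist\big(z_j,\Psi_{s_j}(z_0)\big)\leq Ce^{b\sigma}\delta,\qquad|\log\lambda_j-\tfrac2ns_j|\leq C\delta .
\end{equation}
For small $\delta$ this keeps $P_j$ in $\cK'$, so the iteration continues until $s_j>\sigma$.

Let $s(t)$ be the piecewise linear function with $s(t_j)=s_j$. For $t\in[t_j,t_{j+1}]$, Proposition \ref{prop:step} and Lemma \ref{lem:iteration} show that $\lambda_j^{-1}g(t)$ is $C\delta$-collapsed over $(P_j,G_j)$, and $|s(t)-s_j|\leq C\delta^2$. The statement now follows from \eqref{eq:shadow} and Lemma \ref{lem:nearby}. The number $\sigma$ enters only through $e^{b\sigma}$, and for a $K3$ surface we can take $b=0$ by Lemma \ref{lem:convex} below.
\end{proof}

\section{Immortal flows over $K3$ surfaces}
\label{sec:K3}

From now on $B=S$ and $\cT=\Gr^\circ$. We first solve the finite-dimensional problem, and then return to the Ricci flow.

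\subsection{Attractors of the reduced flow}

The Hodge inner product $\langle\,,\rangle_P$ of $\gamma_P$ equals $Q$ on $P$ and $-Q$ on $P^\perp$, these two spaces being orthogonal. This makes sense for every $P\in\Gr$. Thus $N$, $W$ and $f$ extend to $\Gr\times Y$, which is complete, simply connected and of non-positive curvature.

\begin{lemma}
\label{lem:convex}
The function $f$ is convex on $\Gr\times Y$.
\end{lemma}

\begin{proof}
A geodesic has the form $(e^{sX}P,G^{1/2}e^{sA}G^{1/2})$, where $A$ is symmetric and $X\in\mathfrak{so}(Q)$ is symmetric for $\langle\,,\rangle_P$. Let $w=G^{1/2}(e^1,\ldots,e^k)\in\R^k\otimes H$. Along the geodesic,
\begin{equation}
\label{eq:exponentials}
W=\big|(e^{sA/2}\otimes e^{-sX})w\big|_P^2=\sum_m c_me^{\beta_ms},\qquad c_m>0,\quad\beta_m\in\R .
\end{equation}
The logarithm of such a sum is convex.
\end{proof}

Write $G=e^r\hat G$ with $\hat G\in Y_1=\{\det=1\}$. This splits $Y$ as a Riemannian product, and $f=r+f_1$, where $f_1$ is the restriction of $f$ to $\Gr\times Y_1$. The reduced flow splits into $\dot r=-1/k$ and the downward gradient flow of $f_1$, which we still denote by $\Psi_s$.

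By convexity, $\Psi_s$ does not increase distances for $s\geq0$, and
\[
\frac{d}{ds}\,\frac12\dist(\Psi_sx,y)^2\leq f_1(y)-f_1(\Psi_sx)
\]
for all $x,y$. It follows that $f_1(\Psi_sx)\to\inf f_1$. If the infimum is attained, the distance to each minimizer is non-increasing. The trajectory then accumulates at a minimizer, and hence converges to it. We denote this limit by $\Psi_\infty(x)$.

\begin{prop}
\label{prop:minima}
If $Q|_E$ is degenerate, then $\det N(P(s))\to0$ along every trajectory. Otherwise $f_1$ attains its minimum, precisely on
\[
\cZ=\big\{(P,\hat G): P\in\cA,\ \hat G\text{ is proportional to }N(P)^{-1}\big\},
\]
where $\cA=\{P\in\Gr: E=(E\cap P)\oplus(E\cap P^\perp)\}$. In this case $\Psi_\infty\colon\Gr\times Y_1\to\cZ$ is a submersion.
\end{prop}

\begin{proof}
We have $\tr(\hat GN)\geq k(\det N)^{1/k}$, with equality exactly when $\hat G$ is proportional to $N^{-1}$.

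Suppose that $0\neq u\in E\cap E^\perp$. Choose an isotropic $u'$ with $Q(u,u')=1$. Let $b_s\in O(Q)$ multiply $u$ by $e^{-s}$ and $u'$ by $e^s$, and fix their orthogonal complement. Since $u\in E\subset u^\perp$, the map $b_s$ preserves $E$, with determinant $e^{-s}$. Hence $\det N(b_s^{-1}P)=e^{-2s}\det N(P)$ and $\inf f_1=-\infty$. The first claim follows.

Suppose now that the matrix $Q_E=(Q(e^a,e^b))$ is invertible. As $-N\leq Q_E\leq N$, we have $\det N\geq|\det Q_E|$. Equality holds if and only if all eigenvalues of $N^{-1}Q_E$ are $\pm1$. This means that $E$ is spanned by vectors lying in $P$ or in $P^\perp$, that is, $P\in\cA$. The elements of $\cA$ are the sums of a maximal positive subspace of $E$ and one of $E^\perp$. So $\cA$ is a non-empty connected real-analytic submanifold, and $\cZ$ is the set of minima.

If the second derivative of \eqref{eq:exponentials} vanishes at a point, then $W$ is constant along the geodesic. Thus the kernel of $\nabla^2f_1$ along $\cZ$ is $T\cZ$, and $\cZ$ is a normally attracting manifold of fixed points. By the stable manifold theorem \cite{HPS}, $\Psi_\infty$ is a submersion near $\cZ$. It is one everywhere, because $\Psi_\infty=\Psi_\infty\circ\Psi_s$.
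\end{proof}

Let $\cO\subset\Gr^\circ\times Y$ be the set of initial points for which the path $P(s)$, $s\geq0$, stays in a compact subset of $\Gr^\circ$. It is invariant under scaling of $G$.

\begin{prop}
\label{prop:admissible}
If $E$ is admissible, $\cO$ is open and of full measure. If $E$ is not admissible, take any trajectory starting in $\Gr^\circ\times Y$, and let $[0,s_*)$ be the maximal interval on which $P(s)\in\Gr^\circ$. Then $P(s)$ leaves every compact subset of $\Gamma\backslash\Gr^\circ$ as $s\to s_*$.
\end{prop}

\begin{proof}
Assume that $Q|_E$ is non-degenerate. The planes in $\cA$ span $E^\perp$ if $E$ is negative definite, they span $E$ if $E^\perp$ is negative definite, and they span $H$ otherwise. Therefore $E$ is admissible if and only if $\cA$ lies in no wall.

Let $E$ be admissible. The set $\cO$ is open because $\Psi_s$ does not increase distances. As every trajectory converges, a point lies outside $\cO$ only if its path meets a wall at a finite time or in the limit. The first happens on a null set, since the walls are countable in number and have codimension $3$. Each wall meets $\cA$ in a proper analytic subset and $\Psi_\infty$ is a submersion, so the second also happens on a null set.

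Let $E$ be non-admissible. If $s_*<\infty$, or if $Q|_E$ is non-degenerate, then $P(s)$ converges to a point of a wall, and the claim follows because $\Gamma\backslash\Gr$ is Hausdorff. In the remaining case $\det N(P(s))\to0$. By Minkowski's theorem, the shortest non-zero integral class then has Hodge norm tending to zero, which is impossible on a compact subset of $\Gamma\backslash\Gr^\circ$.
\end{proof}

\subsection{Long-time behaviour}

We can now describe the Ricci flow up to infinite time.

\begin{thm}
\label{thm:immortal}
Let $\cK\subset\Gr^\circ$ be compact and $k\geq1$. There are $\delta_*>0$ and $C$ such that the following holds for every $\TT^k$-bundle over $S$ with independent Euler classes. Assume that the reduced flow from $(P_0,G_0)$ satisfies $P(s)\in\cK$ for all $s\geq0$, and let $g$ be $\delta$-collapsed over $(P_0,G_0)$, with $\delta\leq\delta_*$. Then the Ricci flow of $g$ is immortal, all the conclusions of Theorem \ref{theo:K3} i) hold, and
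\[
\dist\big(P_\infty,\lim_{s\to\infty}P(s)\big)\leq C\delta .
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:minima}, $Q|_E$ is non-degenerate. By \eqref{eq:shadow} with $b=0$, the iteration of Section \ref{sec:iteration} never stops. Hence $s_j\to\infty$ and, by \eqref{eq:it1}, $\eps_j$ and $d(G_j)$ tend to zero.

Let $x_j=(P_j,\hat G_j)$. As $\Psi_s$ does not increase distances, \eqref{eq:pseudo} gives
\[
\dist\big(x_j,\Psi_{s_j-s_i}(x_i)\big)\leq C\sum_{l\geq i}\nu_l\qquad\text{for }j\geq i .
\]
For fixed $i$, the point $\Psi_{s_j-s_i}(x_i)$ tends to $\Psi_\infty(x_i)\in\cZ$, while the right-hand side tends to zero with $i$. Thus $(x_j)$ is a Cauchy sequence and its limit $(P_\infty,\hat G_\infty)$ lies in $\cZ$. This proves \eqref{eq:attractor}. Taking $i=0$ gives the bound on $P_\infty$, and in particular $P_\infty\in\Gr^\circ$.

We turn to the rates. Write $\lambda_jG_j=e^{r_j}\hat G_j$. Since $\sum\nu_j<\infty$, \eqref{eq:Euler} implies that
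\[
\log\lambda_j=\tfrac12s_j+c_1+o(1),\qquad r_j=-\tfrac1ks_j+c_2+o(1)
\]
for some constants $c_1,c_2$. As $f_1(x_j)$ converges, we obtain
\[
t_{j+1}-t_j=\tau_j\frac{\lambda_j}{\eps_j^2}=\tau_j\lambda_j^2e^{-r_j-f_1(x_j)}=\tau_j\exp\Big(\frac{k+1}{k}s_j+c_3+o(1)\Big).
\]
Since $\tau_j=s_{j+1}-s_j\to0$, comparison with an integral gives
\[
t_j\sim\frac{k}{k+1}\exp\Big(\frac{k+1}{k}s_j+c_3\Big)\sim\frac{k}{k+1}\,\frac{\lambda_j}{\eps_j^2}.
\]
So $t_j\to\infty$, the flow is immortal, and $t_{j+1}/t_j\to1$. Moreover, for some $c,c'>0$,
\begin{equation}
\label{eq:rates}
\lambda_j\sim c\,t_j^{p},\qquad e^{r_j}\sim c'\,t_j^{-1/(k+1)},\qquad \frac{\eps_j^2}{\lambda_j}\sim\frac{k}{(k+1)\,t_j}.
\end{equation}

By \eqref{eq:it1} we have $\eps_j^2\geq2^{-j}\eps_0^2$, so \eqref{eq:it2} gives $\|h_j\|_2\leq C\eps_j^2$ for large $j$. For $t\in[t_j,t_{j+1}]$, the metric $\lambda_j^{-1}g(t)$ is therefore within $C\eps_j^2$ of $g_{P_j,G_j}$, modulo diffeomorphisms. These models converge to $(S,\gamma_{P_\infty})$ in the Gromov-Hausdorff sense. Their Ricci curvature is $O(\eps_j^2)$, and the maximum of their curvature tends to $\max|\Rm(\gamma_{P_\infty})|$, which is positive. Finally, the volume of $\lambda_jg_{P_j,G_j}$ is $\lambda_j^2e^{kr_j/2}$. All the assertions now follow from \eqref{eq:rates}.
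\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:K3}]
Part i) follows from Proposition \ref{prop:admissible} and Theorem \ref{thm:immortal}, the open set being $\cO$.

For ii), note that the Ricci-flat metrics on $S$ with $\max|\Rm|\cdot\diam^2\leq D+1$ form a compact subset of $\Gamma\backslash\Gr^\circ$. Indeed, scale them to diameter one. The Gauss-Bonnet formula and $\chi(S)=24$ bound their volume from below, so Cheeger-Gromov compactness for Einstein metrics applies. By Proposition \ref{prop:admissible}, there is thus $\sigma<s_*$ such that $\max|\Rm|\cdot\diam^2>D+1$ for $\gamma_{P(\sigma)}$. We apply Theorem \ref{theo:drift} with $\cK=P([0,\sigma])$. At time $t_*$, this scale-invariant quantity for $g(t_*)$ differs by $O(\delta)$ from its value for $\gamma_{P(\sigma)}$.
\end{proof}

\begin{remark}
Let $k=3$ and let $E$ be a rational point of $\Gr^\circ$. Then $E$ is admissible and $\cA=\{E\}$. On this $7$-manifold, all the flows in Theorem \ref{theo:K3} i) converge up to scale to the single metric $\gamma_E$, which is determined by the topology of the bundle.
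\end{remark}

\section{Ricci flows between two $K3$ metrics}
\label{sec:connect}

In this section we prove Theorem \ref{theo:connect}. We first solve the reduced flow for circle bundles, and then choose the Euler class by equidistribution.

\subsection{Circle bundles}

Fix $P_0\in\Gr^\circ$. Given unit vectors $u_+\in P_0$ and $u_-\in P_0^\perp$, consider the geodesic
\[
P_{u_+,u_-}(\ell)=(P_0\cap u_+^\perp)\oplus\R(\cosh\ell\;u_++\sinh\ell\;u_-),\qquad\ell\in\R .
\]

\begin{lemma}
\label{lem:circle}
Let $k=1$, and assume that the Euler class $e$ is a multiple of $\cosh\ell_0\,u_++\sinh\ell_0\,u_-$, with $\ell_0>0$. Then the path $P(s)$ starting at $P_0$ runs through $P_{u_+,u_-}([0,\ell_0))$ and converges to $P_{u_+,u_-}(\ell_0)$.
\end{lemma}

\begin{proof}
The subgroup $O(2)\times O(18)$ of $O(Q)$ which fixes $P_0$, $u_+$ and $u_-$ preserves $f$. Its fixed set in $\Gr$ is the geodesic $P_{u_+,u_-}$, which is therefore invariant under the flow. Along it, $\langle e,e\rangle_P=Q(e,e)\cosh2(\ell-\ell_0)$.
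\end{proof}

\subsection{Choice of the Euler class}

We use the following case of a theorem of Eskin and McMullen \cite[Theorem 1.2]{EM}. Let $\mathsf{G}$ be a connected non-compact simple Lie group with finite centre, $\mathsf{K}$ a maximal compact subgroup, and $\Gamma_0$ a lattice. If $b\to\infty$ in $\mathsf{G}$, then the images of $\mathsf{K}b$ become equidistributed in $\Gamma_0\backslash\mathsf{G}$. In particular, they eventually meet any given non-empty open set.

\begin{proof}[Proof of Theorem \ref{theo:connect}]
By Proposition \ref{prop:Torelli}, we may assume that $\gamma=\gamma_{P_0}$ and $\gamma'=\gamma_{P_1}$. Let $U\subset\Gr^\circ$ be an open neighbourhood of $P_1$.

Take $\mathsf{G}=SO_0(Q)$, its arithmetic lattice $\Gamma_0=\Gamma\cap\mathsf{G}$, and the stabilizer $\mathsf{K}$ of $P_0$. Let $b_\ell$ be the boost of parameter $\ell$ in the plane of a fixed pair $(u_+,u_-)$. Every point of $\mathsf{K}b_\ell P_0$ has the form $P_{u_+',u_-'}(\ell)$. By equidistribution, there is thus $\ell_0>0$ such that the open set of pairs with $P_{u_+,u_-}(\ell_0)\in\Gamma U$ is not empty.

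A root $\alpha$ has a non-zero projection $\alpha_+$ to $P_0$, since $P_0\in\Gr^\circ$. If $\alpha$ is orthogonal to $P_{u_+,u_-}(\ell)$ for some $\ell$, then $\alpha_+$ is proportional to $u_+$. Hence the geodesic avoids all the walls, except for countably many values of $u_+$. It follows that the set of triples $(u_+,u_-,\ell_0)$ with $\ell_0>0$ and
\[
P_{u_+,u_-}([0,\ell_0])\subset\Gr^\circ,\qquad P_{u_+,u_-}(\ell_0)\in\Gamma U
\]
is open and not empty. The corresponding vectors $\cosh\ell_0\,u_++\sinh\ell_0\,u_-$ span an open set of rays in $H$. One of these rays contains a primitive integral class $e$.

Let $M$ be the circle bundle with Euler class $e$. It is spin because $S$ is, and simply connected because $e$ is primitive. By the Gysin sequence, $H_2(M,\Z)=\Z^{21}$. By Smale's classification \cite{Smale}, $M$ is diffeomorphic to $\#21(S^2\times S^3)$.

Lemma \ref{lem:circle} and Theorem \ref{thm:immortal} show that, for all small $\lambda>0$, the Ricci flow of $g_{P_0,\lambda}$ is immortal and has $P_\infty\in\Gamma U$. As $\lambda\to0$, these metrics converge to $(S,\gamma)$, their Ricci curvature tends to zero, and the maximum of their curvature tends to $\max|\Rm(\gamma)|$. We conclude by letting $U$ shrink to $P_1$, and choosing $\lambda$ small enough at each stage.
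\end{proof}

\end{document}
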